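\documentclass[reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\E{\mathbb E}
\def\FF{\mathfrak F}\def\LL{\mathcal L}\def\CC{\mathcal C}\def\BB{\mathcal B}\def\Sel{\mathcal S}
\def\eps{\varepsilon}
\def\re{\operatorname{Re}}\def\im{\operatorname{Im}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\title{Primitive $L$-functions with prescribed zero statistics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Assume the Riemann hypothesis for $\zeta(s)$. We prove that every stationary point process with a spectral gap of radius $\sigma$ is the limiting distribution of the zeros of a primitive element of the Selberg class whose non-trivial zeros all lie on the critical line. The degree can be any real number greater than $\max(4,1/\sigma)$, and for the largest gap $\sigma$ it cannot be less than $1/\sigma$. The process can also be superposed on the zeros of $\zeta(s)$ without losing primitivity. It follows that both Fourier optimization bounds of Das, Ismoilov and Ramos for long averages of form factors are asymptotically attained in large degree, and that the pair correlation conjecture of Murty and Perelli fails immediately beyond the range in which they proved it.
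\end{abstract}

\maketitle

\section{Introduction}

Montgomery \cite{M} found that the pair correlation of the zeros of $\zeta(s)$ agrees with that of random matrix eigenvalues for test functions of restricted Fourier support, and he conjectured that the restriction is unnecessary. Murty and Perelli \cite{MP} carried the theorem and the conjecture over to the Selberg class. Outside the restricted range only inequalities are available. Das, Ismoilov and Ramos \cite{DIR} used Fourier optimization to place the long averages of the form factor between $1/2$ and, roughly, the degree. The conjectured value is $1$.

This raises the question of which statistics can actually occur. We show that, from degree four on, every point process with a sufficiently wide spectral gap does, and we find the exact width that is needed. The resulting functions show that the distance between the bounds of \cite{DIR} is a feature of the Selberg class and not a loss in the method.

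We assume the Riemann hypothesis for $\zeta(s)$, abbreviated RH. A proof has been announced by Alp\"oge (see \cite{Liu} for a written account), but we keep it as an explicit hypothesis.

\subsubsection*{Notation}
We write $\widehat f(\alpha)=\int_\R f(x)e^{-2\pi i\alpha x}\,dx$ and call the support of $\widehat f$ the \emph{spectrum} of $f$. The letter $p$ denotes a prime and $\boldsymbol\delta$ is the unit mass at $0$.

\subsection{Pair correlation in the Selberg class}
The Selberg class $\Sel$ \cite{S} consists of the series $F(s)=\sum a_F(n)n^{-s}$ with $a_F(n)\ll_\eps n^\eps$ such that:
\begin{enumerate}
\item $(s-1)^rF(s)$ is entire of finite order for some integer $r\ge0$;
\item $\xi_F(s)=Q^s\prod_j\Gamma(u_js+v_j)F(s)$ satisfies $\xi_F(s)=\omega\overline{\xi_F(1-\bar s)}$, where $Q,u_j>0$, $\re v_j\ge0$ and $|\omega|=1$;
\item $\log F(s)=\sum b_F(n)n^{-s}$, where $b_F$ is supported on prime powers and $b_F(n)\ll n^\vartheta$ for some $\vartheta<1/2$.
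\end{enumerate}
The degree is $d_F=2\sum u_j$. A function $F\neq1$ is \emph{primitive} if it has no non-trivial factorization in $\Sel$.

A real sequence $\Gamma$ \emph{has degree $d$} if it has $\sim\frac{dT}{2\pi}\log T$ terms in $[-T/2,T/2]$ and $O(\log(2+|t|))$ terms in $[t,t+1]$. As in \cite{DIR}, its form factor is
\[
\FF_\Gamma(\alpha,T)=\Big(\frac{dT}{2\pi}\log T\Big)^{-1}\sum_{\gamma,\gamma'\in\Gamma\cap[-T/2,T/2]}T^{id\alpha(\gamma-\gamma')}\frac4{4+(\gamma-\gamma')^2}.
\]
If all non-trivial zeros of $F$ lie on the critical line, we say that $F$ \emph{satisfies GRH} and write $\FF_F$ for the form factor of their ordinates.

Let $F$ be primitive of degree $m$ and satisfy GRH. The conjecture of Murty and Perelli implies that $\FF_F(\alpha,T)\,d\alpha$ tends to $\boldsymbol\delta+\min(|\alpha|,1)\,d\alpha$. They proved this for $|\alpha|<1/m$ under the hypothesis
\begin{equation}\tag{MP}
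\sum_{n\le x}|b_F(n)\log n|^2\sim x\log x.
\end{equation}
Under the same assumptions, \cite[Corollary 8]{DIR} gives, for $b\ge1$ and $\ell\ge\ell_0(b,\eps)$,
\begin{equation}\label{DIR}
\frac12-\eps+o(1)<\frac1\ell\int_b^{b+\ell}\FF_F(\alpha,T)\,d\alpha<\frac1{\sqrt2}\cot\frac1{\sqrt2\,m}+\frac1{2m}+\eps+o(1).
\end{equation}
The constant on the right is $m+O(1/m)$.

\subsection{Local statistics}
By a \emph{process} we mean a stationary point process $\Xi$ on $\R$ of intensity one with locally finite second moments. Multiple points are allowed. Its form factor is the measure $\nu_\Xi$ defined by $\E|\sum_{x\in\Xi}g(x)|^2=\int|\widehat g|^2\,d\nu_\Xi$. We say that $\Xi$ \emph{has gap $\sigma$} if $\nu_\Xi=\boldsymbol\delta$ on $(-\sigma,\sigma)$. Such processes are called stealthy \cite{GL}. For example, any random set of $k$ points in $\R/k\Z$, lifted to $\R$ and translated uniformly, has gap $1/k$.

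For $\Gamma$ of degree $d$, let $\Gamma_T$ be the random sequence $\big(\frac{d\log T}{2\pi}(\gamma-t)\big)_{\gamma\in\Gamma}$, with $t$ uniform in $[-T/2,T/2]$. We say that $\Gamma$ \emph{has statistics} $\Xi$ if $\Gamma_T\to\Xi$ in law and $\FF_\Gamma(\alpha,T)\,d\alpha\to\nu_\Xi$ vaguely as $T\to\infty$.

\subsection{The realization theorem}

\begin{theorem}\label{main}
Assume RH. Let $d>4$ be real, let $\Xi$ be a process with gap $\sigma>1/d$, and let $L=1$ or $L=\zeta$. There are $\beta>0$ and a primitive $F\in\Sel$ of degree $d+d_L$ such that:
\begin{enumerate}
\item[(i)] $b_F(p)=b_L(p)+O(p^{-\beta})$, and $b_F(p^k)=b_L(p^k)$ for $k\ge2$;
\item[(ii)] the non-trivial zeros of $F$ are those of $L$ together with the points $\frac12+i\gamma$, where $\gamma$ runs through a real sequence $\Gamma$ of degree $d$;
\item[(iii)] $\Gamma$ has statistics $\Xi$.
\end{enumerate}
Given countably many processes with gap $\sigma$, one can instead arrange that $\Gamma$ has each of them as its statistics along some sequence $T\to\infty$.
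\end{theorem}

The threshold $1/d$ is forced by the following variant of Montgomery's argument.

\begin{proposition}\label{converse}
Let $F\in\Sel$ have degree $d>0$ and satisfy GRH, and suppose that $\FF_F(\alpha,T)\,d\alpha\to\nu$ vaguely. Then $d\nu=n_0\,\alpha\,d\alpha$ on $(0,1/d)$ for a constant $n_0\ge0$.
\end{proposition}

Together these results determine the degrees above four in which a stealthy process occurs, apart from one endpoint.

\begin{corollary}
Assume RH, and let $\sigma>0$ be the largest gap of a process $\Xi$. If $d>\max(4,1/\sigma)$, the zeros of some primitive $F\in\Sel$ of degree $d$ satisfying GRH have statistics $\Xi$. If $d<1/\sigma$, no $F\in\Sel$ of degree $d$ satisfying GRH has this property.
\end{corollary}

\subsection{Applications}
For $L=\zeta$, part (i) and the prime number theorem give (MP). The function $F$ then meets every hypothesis of \eqref{DIR}, and a single $F$ can approach both bounds.

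\begin{corollary}\label{sharp}
Assume RH. For every real $m>5$ there is a primitive $F\in\Sel$ of degree $m$, satisfying GRH and {\rm(MP)}, such that for all $b\ge1$ and $\ell\ge\ell_0(b,m)$,
\[
\limsup_{T\to\infty}\frac1\ell\int_b^{b+\ell}\FF_F(\alpha,T)\,d\alpha\ge m-C,\qquad
\liminf_{T\to\infty}\frac1\ell\int_b^{b+\ell}\FF_F(\alpha,T)\,d\alpha\le\frac12+\frac C{\sqrt m}.
\]
Here $C$ is an absolute constant.
\end{corollary}

The range in the theorem of Murty and Perelli is optimal as well.

\begin{corollary}\label{range}
Assume RH. For every real $m>5$ and every $\eps>0$ there is a primitive $F\in\Sel$ of degree $m$, satisfying GRH and {\rm(MP)}, with
\[
\limsup_{T\to\infty}\ \sup_{1/m<\alpha<1/m+\eps}\FF_F(\alpha,T)=\infty.
\]
\end{corollary}

\begin{remark}
These functions are not automorphic. Their degree need not be an integer, and for $L=1$ they violate Selberg's orthonormality conjecture. Nothing here bears against the conjectures for $\zeta(s)$ or for automorphic $L$-functions \cite{RS}. We do not treat $d\le4$ or the endpoint $d=1/\sigma$.
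\end{remark}

\subsection{Method and earlier work}
We solve the explicit formula for the zeros and the coefficients simultaneously. At height $T$, we lay down independent samples of $\Xi$ in long blocks and join them through the lattice, keeping the spectral gap. Errors of frequency at most $(2+\eps)\log T$ are removed by moving the zeros slightly, which is possible because $d>4$. Higher frequencies are absorbed by the primes $p>T^{2+\eps}$. The random part of the configuration exhibits square-root cancellation, so it can already be absorbed by the primes $p>T^{1+\eps}$. This gives the threshold $1/d$. A sparse set of blocks carries a small random perturbation that obstructs every factorization.

Lagarias and Rodgers \cite{LR} constructed a point process, not attached to an $L$-function, that has the known correlations of zeta zeros and is not the sine process. Regarding an $L$-function as a solution of the explicit formula is the viewpoint of Booker \cite{Bo}. Our count of free parameters was suggested by Fourier interpolation \cite{BRS,KNS}. Placing zeros with the phase of a short Euler product is an idea of Gonek \cite{Gon}. The deformation in Lemma~\ref{flow} is modelled on the passage to real parts along a shifted line studied by Gonek and Ki \cite{GK}. The density bound in Lemma~\ref{basic} is due to Ghosh and Lebowitz \cite{GL}, and constructions like that of Lemma~\ref{sine} appear in \cite{KS,Bj}.

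\section{Configurations with a Spectral Gap}

Fix $0<\sigma<1/4$; implied constants may depend on it. A \emph{configuration} is a non-decreasing sequence $\lambda=(\lambda_j)_{j\in\Z}$ tending to $\pm\infty$ as $j\to\pm\infty$. Put
\[
N_\lambda(y)=j+\tfrac12\quad(\lambda_j<y<\lambda_{j+1}),\qquad S_\lambda(y)=N_\lambda(y)-y.
\]
Let $\CC$ be the set of $\lambda$ for which $S_\lambda$ is bounded and has no spectrum in $(-\sigma,\sigma)$. It contains $\Z$. A random configuration is \emph{invariant} if $(\lambda_{j+1}-1)_j$ has the same law as $\lambda$. We write $z=y+iv$.

\begin{lemma}\label{basic}
{\rm(i)} If $\lambda\in\CC$, then $S_\lambda\ll1$ and $\lambda_j-j\ll1$. The Poisson extension of $S_\lambda$ is the real part of a holomorphic function $h$ with $h(z)\ll_{\sigma'}e^{-2\pi\sigma'v}$ for $v\ge1$ and all $\sigma'<\sigma$.

{\rm(ii)} If $S_\lambda$ is bounded and its Poisson extension is $O(e^{-2\pi\sigma'v})$ for each $\sigma'<\sigma$, then $\lambda\in\CC$.

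{\rm(iii)} Every process with gap $\sigma$ has the law of $\lambda-U$, where $\lambda$ is an invariant random element of $\CC$ and $U$ is independent and uniform in $[0,1]$.
\end{lemma}

\begin{proof}
Fix a positive Schwartz function $K$ with integral one and spectrum in $(-\sigma,\sigma)$.

(i) We have $\sum_jK(y-\lambda_j)=1$, so each unit interval contains $O(1)$ points. Hence $S_\lambda=S_\lambda-K*S_\lambda\ll1$. Define $h(\cdot+iv)$ by applying to $S_\lambda$ the Fourier multiplier $2m(\alpha)e^{-2\pi\alpha v}$, where $m$ is smooth, vanishes near $(-\infty,\sigma']$ and equals $1$ near $[\sigma,\infty)$. Its kernel has $L^1$ norm $O(e^{-2\pi\sigma'v})$.

(ii) A Schwartz function with spectrum in $[-\sigma'',\sigma'']$ is the Poisson integral, at height $v\geq 1$, of a function with $L^1$ norm $O(ve^{2\pi\sigma''v})$. Pair it with $S_\lambda$, take $\sigma''<\sigma'$, and let $v\to\infty$.

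(iii) Almost surely $K*\Xi=1$ at all rational points, so unit intervals contain $O(1)$ points. Testing against a countable dense family shows that $\Xi-dy$ almost surely has no spectrum in $(-\sigma,\sigma)$. If $S_0$ is a primitive of $\Xi-dy$, then $S=S_0-K*S_0$ is the unique primitive with no spectrum there, and it is bounded. The values of $y+S(y)$ lie in one coset of $\Z$. So there is a unique $x\in[0,1)$ for which $\lambda=\Xi-x$, suitably indexed, lies in $\CC$. Integer translations of $\Xi$ do not change $x$, so $\lambda$ is invariant. For a bounded measurable functional $\Phi$ and every $n\geq1$,
\[
\E\int_0^1\Phi(\lambda-y)\,dy=\frac1n\,\E\int_0^n\Phi(\lambda-y)\,dy=\E\,\Phi(\Xi)+O(1/n).\qedhere
\]
\end{proof}

We shall use the reflection principle in the following form.
\begin{quote}
(R) If $G$ is holomorphic for $v>0$, and $\im G$ is bounded on bounded sets and has boundary values $-\pi N_\lambda$, then $ie^G$ extends to a real entire function whose zeros are the $\lambda_j$.
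\end{quote}
Indeed, near a point $x$ of multiplicity $r\ge0$, the imaginary part of $G-r\log(z-x)$ has a constant boundary value in $\pi(\Z+\frac12)$.

For $\lambda\in\CC$ this gives a real entire function $Z(z)=ie^{-\pi i(z+h(z))}$. Put $\phi_v(y)=y+\re h(y+iv)$. For $v>0$,
\begin{equation}\label{mono}
\partial_v\log|Z(y+iv)|=\pi\phi_v'(y)=\sum_j\frac v{(y-\lambda_j)^2+v^2}>0.
\end{equation}
Thus $|Z(z)|\asymp e^{\pi|v|}$ for $|v|\ge1$, and $Z(z)\ll1$ for $|v|\le1$.

\begin{lemma}\label{flow}
For $\lambda\in\CC$ and $\tau>0$ define $\lambda^\tau$ by $\phi_\tau(\lambda_j^\tau)=j$, and put $\lambda^\infty=\Z$. Then $\lambda^\tau\in\CC$, and
\[
\lambda^\tau_{j+1}-\lambda^\tau_j\gg\min(\tau,1),\qquad \lambda_j^\tau-\lambda_j^{\tau'}\ll|1/\tau-1/\tau'|,\qquad\lambda_j^\tau-\lambda_j\ll\tau.
\]
\end{lemma}

\begin{proof}
Let $\Theta(z)=-Z(z-i\tau)/Z(z+i\tau)$. On $\R$ it equals $e^{2\pi i\phi_\tau}$, and $|\Theta|<1$ for $v>0$ by \eqref{mono}. The bounded harmonic function
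\[
\re h(z+i\tau)-\tfrac1\pi\arg(1-\Theta(z))
\]
therefore has boundary values $\lfloor\phi_\tau(y)\rfloor+\frac12-y=S_{\lambda^\tau}(y)$. For $v>\tau$ we have
\[
\Theta(z)=-e^{-2\pi\tau}\exp\big(\pi i(h(z+i\tau)-h(z-i\tau))\big).
\]
So Lemma~\ref{basic}(i) and (ii) give $\lambda^\tau\in\CC$.

By \eqref{mono}, $\min(\tau,1)\ll\phi_\tau'\ll1/\min(\tau,1)$, which gives the first estimate. By Lemma~\ref{basic}(i), $\partial_\tau\phi_\tau\ll\min(\tau^{-1},\tau^{-2})$. Hence $\partial_\tau\lambda_j^\tau\ll\tau^{-2}$, which gives the second. For $0<x\le1$, the Poisson kernel at $\lambda_j+x+i\tau$ gives mass $1-O(\tau/x)$ to $(\lambda_j,\lambda_j+2x)$. Thus $\phi_\tau(\lambda_j+x)\ge j+\frac12-O(\tau/x)$. With the symmetric inequality this gives the third estimate for small $\tau$, and otherwise it is trivial.
\end{proof}

\begin{lemma}\label{interp}
Let $\lambda\in\CC$ have all gaps at least $\rho\in(0,1]$, and fix $\sigma_2<1/2$. There are continuous real functions $w_j(y)\ll_A\rho^{-C}(1+|y-j|)^{-A}$, for every $A$, such that $g(y)=\sum_jw_j(y)g(\lambda_j)$ for all Schwartz functions $g$ with spectrum in $[-\sigma_2,\sigma_2]$.
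\end{lemma}

\begin{proof}
For real $x$, divide $Z$ by $\prod_{|\lambda_j-x|\le4}(z-\lambda_j)$, which has $O(1)$ factors. The quotient is zero-free and $O(1)$ on $|z-x|<3$, and it is $\gg1$ at $x+i$. By Harnack's inequality it is $\gg1$ on $|z-x|\le2$. Hence $|Z'(\lambda_j)|\gg\rho^C$, and $|Z|\gg\rho^Ce^{\pi|v|}$ on the vertical lines through the midpoints of the gaps.

Take a real Schwartz function $K$ with $K(0)=1$ and spectrum in $(\sigma_2-\frac12,\frac12-\sigma_2)$. The residue theorem for $g(z)K(z-y)/((z-y)Z(z))$ gives the formula with
\[
w_j(y)=\frac{Z(y)K(\lambda_j-y)}{Z'(\lambda_j)(y-\lambda_j)}.
\]
The bound follows because $Z'\ll1$ on $\R$.
\end{proof}

\begin{lemma}\label{sine}
Let $a$ be real on $\R$, with $|a|\le1/2$ and spectrum in $[\sigma-\frac12,\frac12-\sigma]$. The zeros of $\sin\pi z-a(z)$ form an element of $\CC$, with $|\lambda_j-j|<1/2$.
\end{lemma}

\begin{proof}
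We have $|a(z)|\le\frac12e^{(\pi-2\pi\sigma)|v|}$. By Rouch\'e's theorem each strip $|y-j|<\frac12$ contains exactly one zero, and it is real by symmetry. Write
\begin{equation}\label{bracket}
\sin\pi z-a(z)=\tfrac i2e^{-\pi iz}\big(1-e^{2\pi iz}+2ia(z)e^{\pi iz}\big).
\end{equation}
The last factor is $1+O(e^{-2\pi\sigma v})$ for $v\geq 0$. It has positive real part on the lines $y\in\Z+\frac12$ and is positive where they meet $\R$. Its argument is therefore bounded, with boundary values $-\pi S_\lambda$. Apply Lemma~\ref{basic}(ii).
\end{proof}

\section{Solving the Explicit Formula}

\subsection{Parameters}
Decrease $\sigma$ so that $1/d<\sigma<1/4$. Choose $\sigma_1\in(1/d,\sigma)$ and $\sigma_2\in(2/d,1/2)$. For $\iota=1,2$ choose $\kappa_\iota\in(\iota,d\sigma_\iota)$ and a real even $\omega_\iota\in C_c^\infty((-d\sigma_\iota,d\sigma_\iota))$ equal to $1$ on $[-\kappa_\iota,\kappa_\iota]$. Fix $\beta$ with
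\begin{equation}\label{beta}
0<20\beta<\min(1-1/\kappa_1,\ 1/2-1/\kappa_2).
\end{equation}
A number $0<\eta\le\beta^2/2$, depending only on these choices, will come from Lemma~\ref{kernel}. Finally $\mu$ is a sufficiently large integer. Implied constants in this section do not depend on $\mu$. Put
\[
\langle t\rangle=(\mu^2+t^2)^{1/2},\qquad\LL(t)=\log\langle t\rangle,\qquad \mathcal G(s)=(s+2\mu)^{d_L}\,\Gamma\big(\tfrac d2(s+3\mu)\big).
\]
Let $\theta(t)=\arg\mathcal G(\frac12+it)$, with $\theta(0)=0$. By Stirling's formula it extends holomorphically to $|\im z|\le1$, with $\theta'(z)=\frac d2\LL(\re z)+O(1)$.

We use an ordinate $t$, of \emph{height} $\langle t\rangle$, and a normalized variable $y$, of height $\langle\theta^{-1}(\pi y)\rangle$. In an estimate attached to a point, $T$ denotes its height, and $U\lessapprox V$ means $U\ll(\log T)^CV$. The heights of two points at distance $r$ have ratio $O(1+r)$. In the presence of a rapidly decreasing weight we may therefore use either.

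\subsection{A random configuration}\label{random}
Partition $\Z$ into intervals $I$, called blocks, with $|I|\asymp T_I^{3\beta}$, where $T_I$ is the height of $\min I$. Select infinitely many positive blocks whose union has density zero and call them \emph{test blocks}. List the given processes as $\Xi_1,\Xi_2,\dots$, each occurring infinitely often. Independently for each $I$ we define a random path $\Lambda^I(r)\in\CC$, $0\le r\le1$.

If $I$ is not a test block and $(q-1)!<T_I\le q!$, take a sample $\lambda^I$ of the configuration that Lemma~\ref{basic}(iii) attaches to $\Xi_q$. Put $\Lambda^I(r)=(\lambda^I)^\tau$ with $\tau=1/(r\log T_I)$.

For test blocks, fix a real even Schwartz function $K_0$ with spectrum in $[\sigma-\frac12,\frac12-\sigma]$ and $\widehat K_0=1$ near $[-\frac14,\frac14]$. Take independent variables $X_n$ uniform in $[-1,1]$, and let $\Lambda^I(r)$ consist of the zeros of
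\begin{equation}\label{test}
\sin\pi z-\pi r\,T_I^{-\eta/2}\sum_{n\in\Z}(-1)^nX_nK_0(z-n).
\end{equation}

In both cases $\Lambda^I(r)$ is invariant, its gaps are $\gg1/\log T_I$, its points are $O(\log T_I)$-Lipschitz in $r$, and $\Lambda^I(0)=\Z$. For $j\in I$ set
\[
r_j=\min\big(1,\ \operatorname{dist}(j,\Z\setminus I)\,|I|^{-1}\log T_I\big),\qquad\lambda_j=\Lambda^I_j(r_j).
\]
If $j_0\in I$ is the integer nearest to $y$, put $\lambda^{[y]}=\Lambda^I(r_{j_0})\in\CC$. The Lipschitz bound gives
\begin{equation}\label{model}
\lambda_j-\lambda_j^{[y]}\lessapprox(1+|j-y|)\,T^{-3\beta}\qquad(j\in\Z).
\end{equation}
(When $j\notin I$, compare both terms with $j$.) In particular $\lambda$ has gaps $\gg1/\log T$. Write $S=S_\lambda$ and $\overline S=\E S$. Both are bounded and have variation $O(1)$ on unit intervals. Since $|\lambda_j-j|<\frac12$ at the ends of each block, the restrictions of $S$ to the intervals $\tilde I=[\min I-\frac12,\max I+\frac12]$ are independent.

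\subsection{The map}
Fix a smooth $\psi\geq0$ supported in $[-1,1]$ with $\sum_{k\in\Z}\psi(u-k)=1$. From now on $k$ runs over the integers greater than $\log\mu-1$. For $c=(c_p)_{p>\mu}$ put
\[
C_k(z;c)=\sum_p\psi(\log p-k)\,c_p\,p^{-iz}.
\]
Let $\BB$ be the set of $c$ such that
\begin{equation}\label{B}
|c_p|\le p^{-1/2-\beta},\qquad|C_k(z;c)|\le e^{-\beta k}\log|z|\quad(|\im z|\le\beta,\ |\re z|\ge e^{2k}).
\end{equation}
It is convex, and compact in the product topology. Take a smooth $\chi$ equal to $1$ on $(-\infty,\beta]$ and to $0$ on $[2\beta,\infty)$, and define
\[
A_c(t)=\frac1\pi\re\sum_k\chi\Big(\frac k{\LL(t)}\Big)C_k(t;c),\qquad Y_c(t)=\frac{\theta(t)}\pi+A_c(t).
\]
If the $k$th term is present, then $|t|\ge\langle t\rangle/2\ge e^{3k}$. So Cauchy's estimates give $A_c^{(n)}\ll_n\mu^{-\beta}\LL$ for $n\geq 0$. Hence $Y=Y_c$ is a diffeomorphism of $\R$ with $Y'\asymp\LL$, and $t$ and $Y(t)$ have comparable heights. Using also the trivial bound $C_k,C_k'\ll e^k$, we get
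\begin{equation}\label{Yprime}
Y_c'(t)\sim\frac d{2\pi}\log|t|\qquad(|t|\to\infty),\quad\text{uniformly in }c\in\BB.
\end{equation}

Let $\mathcal K$ be the set of pairs $(c,e)$ with $c\in\BB$ and $e:\R\to\R$ continuous, $|e(t)|\le\langle t\rangle^{-\eta}$. Let $w_j(y)$ be the weights at $y$ given by Lemma~\ref{interp} for $\lambda^{[y]}$, and put
\begin{equation}\label{Delta}
\Delta_j=\int_\R e(Y^{-1}(y))\,w_j(y)\,dy\lessapprox T^{-\eta},\qquad\lambda_j'=\lambda_j-\Delta_j.
\end{equation}
For large $\mu$ the sequence $\lambda'$ is increasing. Define the uniformly bounded functions
\[
f_1=(S-\overline S)\circ Y,\qquad f_2=(\overline S+S_{\lambda'}-S)\circ Y-e,
\]
so that
\begin{equation}\label{count}
N_{\lambda'}\circ Y-\theta/\pi=f_1+f_2+A_c+e.
\end{equation}

We split $f_\iota$ by frequency. Let $\Phi_\iota(x)=\frac1{2\pi}\int\omega_\iota(u)e^{iux}\,du$ and
\[
W_{\iota,k,x}(u)=\psi(u-k)\big(1-\omega_\iota(u/\LL(x))\big).
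\]
This vanishes unless $\langle x\rangle\le V_\iota:=e^{(k+1)/\kappa_\iota}$, and $V_\iota\le e^k$. Set
\begin{align*}
R_\iota(t)&=\int f_\iota(x)\,\LL(x)\Phi_\iota\big(\LL(x)(t-x)\big)\,dx,\\
M_k(z)&=\sum_\iota\iint f_\iota(x)\,W_{\iota,k,x}(u)\,e^{iu(x-z)}\,du\,dx,\\
\tilde c_p&=\frac{\log p}p\sum_\iota\int f_\iota(x)\Big(1-\omega_\iota\Big(\frac{\log p}{\LL(x)}\Big)\Big)p^{ix}\,dx,\\
E_k(z)&=C_k(z;\tilde c)-M_k(z),\qquad
\tilde e=\frac1\pi\re\sum_kE_k-A_{\tilde c}-R_1-R_2.
\end{align*}
Thus $E_k$ is the error made in replacing an integral over $u$ by a sum over primes. Fourier inversion gives $f_1+f_2=R_1+R_2+\frac1\pi\re\sum_kM_k$ when both sides are tested against a Schwartz function with compact spectrum. Only finitely many $k$ then contribute. In the same sense, once $\sum E_k$ is known to converge,
\begin{equation}\label{split}
f_1+f_2+A_{\tilde c}+\tilde e=\frac1\pi\re\sum_p\tilde c_p\,p^{-it}.
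\end{equation}
In view of \eqref{count}, we look for a fixed point of $(c,e)\mapsto(\tilde c,\tilde e)$.

\subsection{Low frequencies}

\begin{lemma}\label{kernel}
There is $\eta\in(0,\beta^2/2]$ with the following property. For $c\in\BB$, $t\in\R$ and $\iota\in\{1,2\}$, define $\varphi$ by
\[
\varphi(Y(x))\,Y'(x)=\LL(x)\Phi_\iota\big(\LL(x)(t-x)\big).
\]
Then there is a Schwartz function $\varphi_*$ with spectrum in $[-\sigma_\iota,\sigma_\iota]$ such that, for all fixed $n$ and $A$,
\[
\varphi^{(n)}(y),\ \varphi_*^{(n)}(y)\lessapprox(1+|y-Y(t)|)^{-A},\qquad(\varphi-\varphi_*)(y)\lessapprox T^{-2\eta}(1+|y-Y(t)|)^{-A}.
\]
\end{lemma}

\begin{proof}
The bounds for $\varphi^{(n)}$ follow from those for the derivatives of $Y$, and they give $\widehat\varphi(\alpha)\lessapprox\alpha^{-2}$. Choose $\kappa$ and $a$ with $\operatorname{supp}\omega_\iota\subset[-\kappa,\kappa]$ and $\kappa/d<a<\sigma_\iota$. For $a\le|\alpha|\le T^{1/4}$ consider
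\[
\widehat\varphi(\alpha)=\int\LL(x)\Phi_\iota\big(\LL(x)(t-x)\big)e^{-2\pi i\alpha Y(x)}\,dx.
\]
Restrict to $|x-t|\le T^{1/4}$ and replace $\LL(x)$ by $\LL(t)$, both in the kernel and in $A_c$. This costs $\lessapprox T^{-1/2}$.

The modified phase $Y_0$ is real on the real axis and holomorphic in the rectangle $|\re z-t|\le T^{1/4}$, $|\im z|\le\beta/2$. By \eqref{B} it satisfies $Y_0'=\frac d{2\pi}\LL(t)+O(1+\mu^{-\beta}\LL(t))$ there. Also $\Phi_\iota(z)\ll_Ae^{\kappa|\im z|}(1+|z|)^{-A}$. Move the segment to $\im z=-\frac\beta2\operatorname{sgn}\alpha$. Since $da>\kappa$, for large $\mu$ this gives $\widehat\varphi(\alpha)\lessapprox T^{-\eta_0}$ with a fixed $\eta_0\in(0,\frac12]$.

Hence $\int_{|\alpha|\ge a}|\widehat\varphi|\lessapprox T^{-\eta_0/2}$. Take $\varphi_*=\varphi*K$, where $\widehat K$ is smooth, supported in $[-\sigma_\iota,\sigma_\iota]$ and equal to $1$ on $[-a,a]$. Then $\varphi-\varphi_*\lessapprox\min\big(T^{-\eta_0/2},(1+|y-Y(t)|)^{-2A}\big)$, and $\eta=\min(\eta_0/8,\beta^2/2)$ works.
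\end{proof}

\begin{lemma}\label{low}
For every outcome of the random choices and every $(c,e)\in\mathcal K$, we have $R_\iota(t)\lessapprox T^{-2\eta}$.
\end{lemma}

\begin{proof}
We have $R_\iota(t)=\int\varphi\cdot(f_\iota\circ Y^{-1})\,dy$. Let $S_*=S_{\lambda^{[Y(t)]}}$. By Lemma~\ref{kernel} and \eqref{model},
\[
\int\varphi S-\int\varphi_*S_*\lessapprox T^{-2\eta}.
\]
Taking expectations gives the same bound with $\overline S$ and $\E S_*$. For $\iota=1$ the integrals against $\varphi_*$ vanish because $\sigma_1<\sigma$. This bounds $R_1$.

Let $\iota=2$. By invariance $\E S_*$ has period one, and it has mean zero. It is therefore orthogonal to $\varphi_*$, so $\int\varphi\overline S\lessapprox T^{-2\eta}$. Next,
\[
\int\varphi\,(S_{\lambda'}-S)=\sum_j\int_{\lambda_j-\Delta_j}^{\lambda_j}\varphi,
\]
which differs from $\sum_j\Delta_j\varphi(\lambda_j)$ by $\lessapprox T^{-2\eta}$. By \eqref{Delta}, what remains of $R_2(t)$ is
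\[
\int e(Y^{-1}(y))\Big(\sum_jw_j(y)\varphi(\lambda_j)-\varphi(y)\Big)dy.
\]
The bracket vanishes if $\varphi$ and $\lambda_j$ are replaced by $\varphi_*$ and $\lambda_j^{[y]}$. By Lemmas~\ref{interp} and~\ref{kernel} and by \eqref{model}, it is $\lessapprox T^{-2\eta}(1+|y-Y(t)|)^{-2}$.
\end{proof}

\subsection{High frequencies}

\begin{lemma}\label{high}
With probability at least $1/2$, the following holds for all $(c,e)\in\mathcal K$, all $p$ and $k$, and all $z$ with $|\im z|\le\beta$:
\[
|\tilde c_p|\le p^{-1/2-\beta},\qquad|E_k(z)|\le\tfrac12e^{-\beta k}\log(3+|z|).
\]
\end{lemma}

\begin{proof}
Write $\mathcal M=\log(3+|z|)$ and $E_k(z)=\sum_\iota\int f_\iota(x)D_\iota(z,x)\,dx$, where, with $W=W_{\iota,k,x}$,
\[
D_\iota(z,x)=\sum_p\frac{\log p}pW(\log p)\,p^{i(x-z)}-\int W(u)e^{iu(x-z)}\,du.
\]
The derivatives of $W$ are uniformly bounded. Apply the explicit formula for $\zeta$. Under RH a zero $\frac12+i\gamma$ contributes $O(e^{(\beta-1/2)k}(1+|\gamma+x-z|)^{-2})$. The trivial zeros and the higher prime powers contribute $O(e^{(\beta-1/2)k})$. Thus
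\begin{equation}\label{RH}
D_\iota(z,x)\ll k\,e^{(\beta-1/2)k}\mathcal M.
\end{equation}
Integrating trivially over $|x|\le V_2$ and using \eqref{beta}, we find that $f_2$ contributes $O(ke^{-19\beta k}\mathcal M)$ to $E_k$ and $O(p^{-1/2-20\beta}\log p)$ to $\tilde c_p$.

For $f_1$ we also need the bound $\|D_1(z,\cdot)\|_2\ll ke^{\beta k}$. To prove it, expand $W$ by Fourier inversion, using $\widehat W(\xi)\ll(1+|\xi|)^{-2}$ uniformly in $x$. By Minkowski's inequality, the sum over primes is controlled by the $L^2$ norms of $\sum_{|\log p-k|\le1}p^{-1+i(x-z)}\log p$ over intervals of length $2e^k$. These are $O(k^{1/2}e^{\beta k})$ by the mean value theorem for Dirichlet polynomials. The integral over $u$ is $O(e^{\beta k}(1+|x-z|)^{-2})$. Taking the geometric mean with the $L^2$ bound that follows from \eqref{RH}, we get
\begin{equation}\label{L2}
\|D_1(z,\cdot)\|_2\ll ke^{\beta k}(V_1e^{-k})^{1/4}\mathcal M^{1/2}\ll ke^{-4\beta k}\mathcal M^{1/2}.
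\end{equation}

Fix $c$ and a deterministic function $G$ supported in $\langle x\rangle\le V_1$. The integrals of $f_1G$ over the intervals $Y_c^{-1}(\tilde I)$ are independent and centred. The relevant intervals have length $O(e^{3\beta k})$. By the Cauchy--Schwarz and Hoeffding inequalities, there is a constant $C_0$ such that
\begin{equation}\label{hoeff}
\Big|\int f_1G\Big|\le C_0\,e^{3\beta k}\mathcal M^{1/2}\|G\|_2
\end{equation}
outside an event of probability at most $4\exp(-e^{3\beta k}-2\mathcal M)$.

On $\langle x\rangle\le V_1$ the function $Y_c$ involves only the $c_p$ with $p\le e^{2\beta k+1}$. In these coordinates $\BB$ has an $e^{-10k}$-net with $\exp(O(ke^{2\beta k}))$ elements. For each $c$ in the net, apply \eqref{hoeff} to $G=D_1(z,\cdot)$ for every $z\in e^{-10k}\Z[i]$ in the strip. Apply it also, with $\mathcal M=1$, to $G(x)=(1-\omega_1(\log p/\LL(x)))p^{ix}$ for $k\le\log p<k+1$. The exceptional probabilities, summed over all these choices and all $k$, total less than $1/2$ when $\mu$ is large.

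Passing to arbitrary $c$ and $z$ changes the integrals by $O(e^{-k})$. This is because $S-\overline S$ has bounded variation on unit intervals and $D_1,\partial_zD_1\ll e^k$. By \eqref{L2} and \eqref{beta}, the function $f_1$ therefore contributes $O(ke^{-\beta k}\mathcal M)$ to $E_k$. Since the inequality in \eqref{beta} is strict, the exponent $4\beta$ in \eqref{L2} can be slightly increased, so this contribution is in fact $o(e^{-\beta k}\mathcal M)$ as $k\to\infty$. The contribution of $f_1$ to $\tilde c_p$ is $O(p^{-1/2-7\beta}\log p)$. As $k>\log\mu-1$ and $p>\mu$, the lemma follows for large $\mu$.
\end{proof}

\subsection{The fixed point}

\begin{proposition}\label{fixed}
On the event of Lemma~\ref{high}, there is $(c,e)\in\mathcal K$ such that the numbers $\gamma_j=Y_c^{-1}(\lambda_j')$ satisfy
\begin{equation}\label{exact}
N_\gamma(t)-\frac{\theta(t)}\pi=\frac1\pi\re\sum_pc_p\,p^{-it}
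\end{equation}
when tested against Schwartz functions with compact spectrum.
\end{proposition}

\begin{proof}
Two integrations by parts in $u$ give $M_k(z)\ll1/|z|$ for $|\re z|\ge e^{2k}$ and $|\im z|\le\beta$. With Lemma~\ref{high} this shows that $\tilde c\in\BB$. Writing $\chi_k=\chi(k/\LL(t))$, we have
\[
\tilde e=\frac1\pi\re\sum_k\big((1-\chi_k)E_k-\chi_kM_k\big)-R_1-R_2\lessapprox T^{-\beta^2}+T^{-1}+T^{-2\eta}
\]
by Lemmas~\ref{low} and~\ref{high}. Since $T\ge\mu$, we get $|\tilde e|\le T^{-\eta}$ for large $\mu$. So the map sends the closed convex set $\mathcal K$ into itself.

Give $e$ the topology of locally uniform convergence. If $(c,e)$ converges, then so do $Y_c$ and each $\Delta_j$, and the $f_\iota$ converge boundedly in $L^1_{\rm loc}$. The series for $\tilde e$ converges locally uniformly, uniformly on $\mathcal K$. Moreover the derivatives of the functions $\tilde e$ are uniformly bounded on compact sets: use Cauchy's estimate for $E_k$ and differentiate $R_\iota$ under the integral. Hence the map is continuous and has relatively compact image. The Schauder--Tychonoff theorem provides a fixed point, and \eqref{count} and \eqref{split} give \eqref{exact}.
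\end{proof}

\section{Proof of Theorem \ref{main}}

We now fix $\mu$. Two further events, each of probability one and defined without reference to the fixed point, will appear below. Fix an outcome lying in both of them and in the event of Lemma~\ref{high}. Take $c$ and $\Gamma=(\gamma_j)$ from Proposition~\ref{fixed}, and put
\[
H(s)=\exp\Big(\sum_pi\,c_p\,p^{1/2-s}\Big)\quad(\re s>1),\qquad F=LH.
\]

\subsection{The axioms}
Part (i) and the Euler product axiom follow from \eqref{B}. The coefficients of $H$ are multiplicative and bounded by $1$, so $a_F(n)\ll_\eps n^\eps$.

By \eqref{count}, the left side of \eqref{exact} is $O(\LL(t))$. Let $U$ be its Poisson extension to $\re s>1/2$. We claim that $\pi U=\im\log H$ for $\re s>1$. To see this, split the Poisson kernel into a Schwartz function and a function that is $O((1+t^2)^{-1})$ with spectrum near $0$. The identity \eqref{exact} applies to the first part by truncating its Fourier transform, which decays exponentially. It applies to the second part after multiplication by $K(\eps t)$, where $K$ is Schwartz with compact spectrum and $K(0)=1$, on letting $\eps\to0$.

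Thus $\log H$ continues to $\re s>1/2$, and $\im\log(\mathcal GH)$ has boundary values $\pi N_\gamma(t)$. Apply (R) with $s=\frac12-iz$. We find that $\xi=i\mathcal GH$ is entire, that $\xi(s)=\overline{\xi(1-\bar s)}$, and that its zeros are the points $\frac12+i\gamma_j$. The gradient estimate for $U$ gives $H'/H\ll\log(2+|s|)/(\re s-\frac12)$. Hence
\[
\log|\xi(s)|\le C(1+|s|)^2\big(1+\log^+|\re s-\tfrac12|^{-1}\big).
\]
Averaging over unit discs shows that $\xi$ has finite order.

If $L=1$, then $F=-i\xi/\mathcal G$ is entire and lies in $\Sel$. If $L=\zeta$, the only pole of $H$ is at $-2\mu$, where it cancels a trivial zero of $\zeta$. The gamma factor is admissible because, by Gauss's multiplication formula,
\[
(s+2\mu)\Gamma(s/2)=C\,(\mu+1)^{s/2}\,\Gamma\Big(\frac{s/2+\mu}{\mu+1}+1\Big)\prod_{j=0}^{\mu-1}\Gamma\Big(\frac{s/2+j}{\mu+1}\Big).
\]
So in both cases $F\in\Sel$ has degree $d+d_L$ and satisfies (ii). We also record that
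\begin{equation}\label{trivial}
F(-2\mu)\ne0,\quad\text{and the zeros of $F$ off the critical line lie in }(-\infty,-2].
\end{equation}

\subsection{The statistics}
For any sequence of degree $d$ and any $g$ with $\widehat g\in C_c^\infty$, expanding the square gives
\begin{equation}\label{variance}
\E\Big|\sum_{x\in\Gamma_T}g(x)\Big|^2=\int|\widehat g(\alpha)|^2\,\FF_\Gamma(\alpha,T)\,d\alpha+o(1).
\end{equation}
Indeed, the endpoints contribute $o(1)$, and inserting the weight $4/(4+(\gamma-\gamma')^2)$ costs $O(1/\log T)$.

Let $\Phi(\lambda)=\exp(-\sum_jg(\lambda_j))$, with $g$ in a countable dense set of non-negative functions in $C_c(\R)$. For blocks that are not test blocks, the variables $\int_{\tilde I}\Phi(\lambda^I-y)\,dy$ are independent and bounded by $|I|$. Their means are $|I|\,\E\Phi(\Xi_q)$, where $\Xi_q$ is the process assigned to $I$. By Hoeffding's inequality and the Borel--Cantelli lemma, almost surely their sum over the blocks in $[-N,N]$ differs from its mean by $o(N)$. This is our first event.

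By Lemma~\ref{flow} and \eqref{Delta}, we have $\lambda_j'=\lambda_j^I+O(1/\log T_I)$ for all but $O(|I|/\log T_I)$ indices $j$ of such a block. The test blocks have density zero. By \eqref{Yprime}, therefore, $\Gamma_T\to\Xi$ in law as $T\to\infty$ if all $\Xi_q$ equal $\Xi$. In general the convergence holds along the numbers $T=2\cdot q!$ with $\Xi_q=\Xi$. For a Schwartz function $g$ the sums $\sum_{x\in\Gamma_T}g(x)$ are uniformly bounded, so their second moments converge too. Now \eqref{variance} gives (iii) and the last assertion of the theorem.

\subsection{Primitivity}
We use two known facts. First, the only element of $\Sel$ of degree less than one is $1$ \cite{CG}, and those of degree one are $\zeta(s)$ and the functions $L(s+i\tau,\chi)$ with $\tau$ real and $\chi$ primitive and non-principal \cite{KP}. Second, for $G\in\Sel$ and $\widehat g\in C_c^\infty$ the explicit formula reads
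\begin{multline}\label{EF}
\sum_{\rho\ne0,1}g\Big(\frac{\rho-1/2}i\Big)=\frac1\pi\int g\,\theta_G'-\frac1{2\pi}\sum_n\frac{\log n}{\sqrt n}\Big(b_G(n)\,\widehat g\Big(\frac{\log n}{2\pi}\Big)+\overline{b_G(n)}\,\widehat g\Big(-\frac{\log n}{2\pi}\Big)\Big)\\
+O_G\big(|g(i/2)|+|g(-i/2)|\big).
\end{multline}
Here $\rho$ runs over the non-trivial zeros, and $\theta_G'(t)=\frac{d_G}2\log|t|+C_G+O(1/|t|)$ as $|t|\to\infty$.

Put $\mathsf k_j=(-1)^jK_0(j)$. The next lemma says that the perturbation \eqref{test} is visible at low frequencies wherever a subset of the zeros begins or ends. Call $j$ a \emph{jump} of $B\subset\Z$ if exactly one of $j$, $j+1$ lies in $B$.

\begin{lemma}\label{jump}
There are a real Schwartz function $\Psi$ with spectrum in $[-\beta/d,\beta/d]$ and constants $c_1,C_1>0$ with the following property. If $0$ is a jump of $B$, then $|\sum_{j\in B}\Psi'(j)\mathsf k_{j-n}|\ge c_1$ for some $|n|\le C_1$.
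\end{lemma}

\begin{proof}
By Poisson summation, the Fourier series $\widehat{\mathsf k}$ equals $1$ near $[\frac14,\frac34]$. So $\cos2\pi\alpha\ge c_0-2|\widehat{\mathsf k}(\alpha)|^2$ for all $\alpha$ and some $c_0>0$. For real $u\in\ell^2(\Z)$, Parseval's identity gives
\[
2\|\mathsf k*u\|_2^2\ge c_0\|u\|_2^2-\sum_ju_ju_{j+1}.
\]
Take $\Psi(y)=M\Psi_0(y/M)$, where $\Psi_0$ is real and Schwartz with compact spectrum, $\Psi_0'(0)=1$, and $M$ is large. Let $g_j=\Psi'(j)$ and let $\nabla$ be the forward difference. Then $\|\nabla g\|_2\ll M^{-1/2}$.

Put $u=g\,\nabla1_B$, so that $\|u\|_2\ge1$. Consecutive values of $\nabla1_B$ have non-positive product. So $u_ju_{j+1}$ can be positive only if $g_jg_{j+1}<0$, and hence $\sum u_ju_{j+1}\le\|\nabla g\|_2^2$. For large $M$ we obtain $\|\mathsf k*u\|_2^2\ge c_0/4$. Since $\|\nabla(g1_B)-u\|_2\le\|\nabla g\|_2$, it follows that $\|\mathsf k*(g1_B)\|_2\gg1$ for a fixed large $M$. The sequence $\mathsf k*(g1_B)$ decays rapidly, uniformly in $B$, which gives the claim.
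\end{proof}

Suppose that $F=G_1G_2$ with $G_1,G_2\in\Sel\setminus\{1\}$. Every zero of a factor, except possibly $s=1$, is a zero of $F$. Now $\zeta(-2\mu)=0$, and $L(s+i\tau,\chi)$ vanishes at $-i\tau$ or at $-1-i\tau$. So \eqref{trivial} shows that both factors have degree greater than one.

Allot each non-trivial zero of $L$ and each $\gamma_j$ to one of the factors, respecting multiplicities. Let $B$ be the set of $j$ allotted to $G_1$. Applying \eqref{EF} to translates of fixed test functions and using positivity, we see that each of $G=G_1,G_2,L$ has $(d_G+o(1))\frac{x}{2\pi}\log t$ zeros with ordinates in $[t,t+x]$, for fixed $x>0$. Since $d_{G_1},d_{G_2}>d_L$, it follows from \eqref{Yprime} that
\begin{equation}\label{runs}
\text{for fixed $w>0$ and large height $T$, any $\lceil w\log T\rceil$ consecutive indices include a jump of $B$.}
\end{equation}

Let $I$ be a test block of large height $T=T_I$. Put $N=|I|$, $\eps=T^{-\eta/2}$ and $D=\frac d{2\pi}\log T$. For $j$ in the middle half $I'$ of $I$, \eqref{test} and \eqref{Delta} give
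\begin{equation}\label{linear}
\lambda_j'-j-\eps\sum_nX_n\mathsf k_{j-n}\lessapprox\eps^2.
\end{equation}
Let $\mathcal J=\theta^{-1}(\pi\tilde I)$. By \eqref{EF}, for $t\in\mathcal J$,
\begin{equation}\label{G1}
\sum_{G_1(1/2+i\gamma)=0}\Psi(D(\gamma-t))=\re\sum_{1\le n\le T^\beta}m_nn^{-it}+O(T^{-1/2}),
\end{equation}
where $|m_n|\le T$ and, after rounding, $m_n\in T^{-2}\Z[i]$. The term $m_1$ accounts for the gamma factor.

Fix a small $w>0$. We record the following \emph{data}:
\begin{itemize}
\item the numbers $m_n$;
\item an approximation $c^*$ to $c$ from a fixed $T^{-2}$-net of $\BB$ in the coordinates $p\le T^{5\beta/2}$;
\item the zeros of $L$ with ordinates in $\mathcal J$ that are allotted to $G_1$;
\item the set $B\cap I'$, and $J=\lfloor N/(20w\log T)\rfloor$ of its jumps $j_1,\dots,j_J$, lying in the middle quarter of $I$ and at least $w\log T$ apart.
\end{itemize}
Such jumps exist by \eqref{runs}. Since $N\asymp T^{3\beta}$, there are at most $e^{C_2N}$ possible data, with $C_2$ independent of $w$ and of the factorization.

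Put $t_q=Y_{c^*}^{-1}(j_q)$ and $\varphi_q(y)=\Psi\big(D(Y_{c^*}^{-1}(y)-t_q)\big)$. Take $t=t_q$ in \eqref{G1}. Zeros not covered by the data contribute negligibly, and $Y_c-Y_{c^*}\ll T^{-1}$ on $\mathcal J$. Inserting \eqref{linear} and dividing by $\eps$, we obtain for large $T$
\begin{equation}\label{constraint}
\Big|\sum_nM_{qn}X_n-x_q\Big|\le\eps^{1/2}\quad(1\le q\le J),\qquad M_{qn}=\sum_{j\in B\cap I'}\varphi_q'(j)\,\mathsf k_{j-n}.
\end{equation}
The numbers $x_q$ and $M_{qn}$ depend only on the data.

We now bound the probability of \eqref{constraint} for fixed data. By \eqref{Yprime}, $\varphi_q'(j)=\Psi'(j-j_q)+o(1)$ on $I'$, with uniform rapid decay in $j-j_q$. So $M_{qn}\ll(1+|n-j_q|)^{-2}$, and Lemma~\ref{jump} gives $n_q=j_q+O(1)$ with $|M_{qn_q}|\ge c_1/2$. The off-diagonal row sums of the $J\times J$ matrix $(|M_{qn_{q'}}|)$ are $o(1)$. Hence $(M_{qn_{q'}})$ has an inverse of norm $O(1)$ on $\ell^\infty$.

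Conditionally on the other $X_n$, the inequalities \eqref{constraint} thus confine $(X_{n_1},\dots,X_{n_J})$ to a cube of side $O(\eps^{1/2})$. For large $T$ this has probability at most
\[
\eps^{J/3}\le\exp\big(-\eta N/(130w)\big).
\]
Choose $w$ so that $\eta/(130w)>C_2+1$. Then the probability that \eqref{constraint} holds for some data is at most $e^{-N}$. By the Borel--Cantelli lemma, almost surely this happens for only finitely many test blocks. This is our second event. A factorization would make it happen for all high test blocks, so $F$ is primitive. \qed

\section{Form Factors}

\subsection{Proof of Proposition \ref{converse}}
Let $\widehat g\in C_c^\infty((0,1/d))$ and apply \eqref{EF} to $x\mapsto g\big(\frac{d\log T}{2\pi}(x-t)\big)$. The gamma term and the error term tend to zero in mean square over $|t|\le T/2$. What remains is a single Dirichlet polynomial, of length at most $T^{1-\eps}$ for some $\eps>0$. The mean value theorem and \eqref{variance} give
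\[
\int|\widehat g|^2\,d\nu=\lim_{T\to\infty}\frac1{(d\log T)^2}\sum_n\frac{|b_F(n)\log n|^2}n\Big|\widehat g\Big(\frac{\log n}{d\log T}\Big)\Big|^2.
\]
For $a>1$, replace $T$ by $T^a$ and $\widehat g(\alpha)$ by $\widehat g(a\alpha)$. This shows that $\int|\widehat g(a\alpha)|^2\,d\nu=a^{-2}\int|\widehat g|^2\,d\nu$. Hence $\alpha^{-2}d\nu$ is dilation invariant on $(0,1/d)$, so it is a multiple of $d\alpha/\alpha$. \qed

\subsection{Proof of Corollary \ref{sharp}}
We apply Theorem~\ref{main} with $L=\zeta$ and $d=m-1$. The weight $4/(4+u^2)$ is positive definite. So for a bounded interval $E$, Minkowski's inequality gives
\begin{equation}\label{mink}
\Big|m\Big(\int_{E/m}\FF_F\,d\alpha\Big)^{1/2}-d\Big(\int_{E/d}\FF_\Gamma\,d\alpha\Big)^{1/2}\Big|\le\Big(\int_E\FF_\zeta\,d\alpha\Big)^{1/2}.
\end{equation}
Under RH, $\int_E\FF_\zeta\,d\alpha\ll1+|E|$ for large $T$ \cite{Go}. Take $E=m[b,b+\ell]$. Let $\mathcal A_F$ and $\mathcal A_\Gamma$ be the averages of $\FF_F$ over $E/m$ and of $\FF_\Gamma$ over $E/d$. Then
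\begin{equation}\label{avg}
\mathcal A_F^{1/2}=(d/m)^{1/2}\mathcal A_\Gamma^{1/2}+O(m^{-1/2}).
\end{equation}

Let $k=\lceil d\rceil-1$. For $M\in\{1,2,\dots,\infty\}$ let $\Xi^{(M)}$ be a uniform translate of the multiset $\{kj+r/M:j\in\Z,\ 0\le r<k\}$. These processes have gap $1/k>1/d$, and we realize all of them by one function $F$. Their form factors are
\[
\nu^{(M)}=\frac1k\sum_{j\in\Z}\mathcal F_k\Big(\frac j{kM}\Big)\boldsymbol\delta_{j/k},\qquad\mathcal F_k(x)=\frac1k\Big(\frac{\sin\pi kx}{\sin\pi x}\Big)^2.
\]
For $M=\infty$ there is a unit mass at each multiple of $1/k$. Along the corresponding heights, $\liminf\mathcal A_\Gamma\ge k-1$.

Next let $x=1-k^{-1/2}$ and $M=\lceil m(b+\ell)/(dx)\rceil$. Then $E/d\subset[0,xM]$, its length is $\sim xM$ as $\ell\to\infty$, and
\[
\nu^{(M)}([0,xM])=M\int_0^x\mathcal F_k+O_k(1)=M\big(\tfrac12+O(k^{-1/2})\big)+O_k(1).
\]
So for large $\ell$ we have $\limsup\mathcal A_\Gamma\le\frac12+O(m^{-1/2})$ along the heights that correspond to $M$. Both inequalities now follow from \eqref{avg}. \qed

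\subsection{Proof of Corollary \ref{range}}
Again let $L=\zeta$ and $d=m-1$. Choose a sequence of $T$ along which $\FF_\zeta\,d\alpha$ converges vaguely. Choose $x_0$ with $1<x_0<\min(1+\eps,d/4)$ that is not an atom of the limit, and put $\sigma=x_0/d$. Apply Lemma~\ref{sine} to
\[
a(z)=\tfrac12\cos\big(2\pi(\tfrac12-\sigma)z+\vartheta\big),
\]
with $\vartheta$ uniform modulo $2\pi$. This gives an invariant random element $\lambda$ of $\CC$, whose uniform translate $\Xi$ is a process with gap $\sigma$.

For large $\im z$, the logarithm of the last factor in \eqref{bracket} is $\frac i2e^{-i\vartheta}e^{2\pi i\sigma z}$ plus terms of higher frequency. So $S_\lambda$ has a non-zero Fourier--Bohr coefficient at $\sigma$, and $\nu_\Xi$ has an atom there. Let $F$ realize $\Xi$. By \eqref{mink} there is $c_2>0$ such that, along our sequence, $\liminf\int_{E/m}\FF_F\,d\alpha\ge c_2$ for every sufficiently small open interval $E\ni x_0$. Letting $E$ shrink completes the proof. \qed

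\end{document}
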